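\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lb}{\overline\Lambda}
\newcommand{\mg}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\con}[1]{\xleftrightarrow{#1}}

\title{Sharpness of the phase transition for $P(\varphi)_2$ quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

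\begin{abstract}
We study the two-dimensional Euclidean quantum field theory with interaction $P(\varphi)-\sigma\varphi^2$, where $P$ is an arbitrary even polynomial of degree at least four that is bounded below. We prove that it has a unique vacuum and a mass gap for every $\sigma$ below the onset of spontaneous magnetisation, and long-range order for every $\sigma$ above it. The proof rests on a differential inequality whose constants do not depend on the lattice spacing. We obtain it from an OSSS inequality for blocks of unit size, by comparing the effect of setting the field to zero on a block with that of an infinitesimal change of mass. No use is made of the GHS inequality, the Lebowitz inequality or the Lee--Yang theorem, which are unavailable for $\varphi^6_2$ and the theories of higher degree.
\end{abstract}

\section{Introduction}

Fix an even real polynomial $P$ of degree $2m\geq4$ with positive leading coefficient. The $P(\varphi)_2$ model in the square $(-n,n)^2$ is the law of a random distribution $\varphi$, defined by
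\[
\langle F\rangle_{n,\sigma,h}=\frac1Z\int F(\varphi)\exp\Big(-\int_{(-n,n)^2}\wick{P(\varphi)-\sigma\varphi^2-h\varphi}\,\mathrm dx\Big)\,\mathrm d\nu_n(\varphi).
\]
Here $\sigma\in\R$, $h\geq0$, and $\nu_n$ is the centred Gaussian measure with covariance $(1-\Delta)^{-1}$ and Dirichlet boundary conditions. The colons denote Wick ordering with respect to the covariance $(1-\Delta)^{-1}$ of the whole plane. The parameter $\sigma$ plays the role of an inverse temperature, and $h$ is an external field.

These models are the basic examples of constructive quantum field theory; see the books \cite{Sim74,GJ87}. Following Nelson's proof of stability \cite{Nel66}, Guerra, Rosen and Simon \cite{GRS75} showed that they are limits of lattice ferromagnets. Nelson \cite{Nel73} deduced that their moments converge as $n\to\infty$. The limit $\langle\cdot\rangle_{\sigma,h}$ is called the \emph{half-Dirichlet state}, and it defines a relativistic quantum field theory. Write $\langle\varphi(f)\rangle_{\sigma,h}=\mg(\sigma,h)\int f$. The \emph{spontaneous magnetisation} and the \emph{critical point} are
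\[
\mg^*(\sigma):=\lim_{h\downarrow0}\mg(\sigma,h),\qquad \sigma_c:=\inf\{\sigma\in\R:\mg^*(\sigma)>0\}.
\]

The two ends of this family have been studied extensively. After a change of scale, very negative values of $\sigma$ correspond to weak coupling, where Glimm, Jaffe and Spencer \cite{GJS74} proved that the vacuum is unique and that the Hamiltonian has a gap above it, the \emph{mass gap}. Large values of $\sigma$ correspond to the low-temperature regime of \cite{GJS75,Imb81}, in which the symmetry $\varphi\mapsto-\varphi$ is broken. These results leave room for a whole interval of values of $\sigma$ at which the theory has neither a mass gap nor a spontaneous magnetisation. Our main theorem rules this out. Below, $f_x=f(\cdot-x)$.

\begin{theorem}\label{thm:main}
Let $P$ be an even polynomial of degree at least $4$ with positive leading coefficient.
\begin{enumerate}[(i)]
\item For every $\sigma<\sigma_c$ there is $c>0$ such that, for all $f,g\in C_c^\infty(\R^2)$ and $x\in\R^2$,
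\[
|\langle\varphi(f)\varphi(g_x)\rangle_{\sigma,0}|\leq C_{f,g,\sigma}\,e^{-c|x|}.
\]
In particular, the theory has a unique vacuum and a positive mass gap.
\item For every $\sigma>\sigma_c$ and every non-negative $f\in C_c^\infty(\R^2)$ with $f\geq1$ on $[-2,2]^2$,
\[
\inf_{x\in\R^2}\langle\varphi(f)\varphi(f_x)\rangle_{\sigma,0}>0.
\]
In particular, the vacuum is degenerate.
\item There is $c>0$ such that $\mg^*(\sigma)\geq c(\sigma-\sigma_c)$ for every $\sigma\in[\sigma_c,\sigma_c+1]$.
\end{enumerate}
\end{theorem}

The proof uses no expansion. It does not require $\sigma_c$ to be finite, except to give a meaning to (iii). We make no claim at $\sigma_c$, where the behaviour depends on $P$: some sextic theories have three coexisting phases \cite{Gaw78}.

Earlier results on the mass gap away from the reach of expansions mostly concern quartic interactions. For $\varphi^4_2$, there is a gap at every $h\neq0$ \cite{GRS75b}, and the existence of a critical point was studied by McBryan and Rosen \cite{MR76}. More recently, finite susceptibility was shown to imply a log-Sobolev inequality \cite{BD24} and uniqueness of the invariant measure of the dynamics \cite{BDW25}; see \cite{Erg26} for ergodicity and a mass gap in $\varphi^4_3$. Bauerschmidt, Dagallier and Weber \cite{BDW25} point out that sharpness of the transition, although well established on the lattice, had not been obtained in the continuum. Theorem~\ref{thm:main} includes the quartic case, but its main content is in degree six and higher, where the correlation inequalities special to $\varphi^4$ are lost.

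On a fixed lattice, sharpness was proved by Aizenman, Barsky and Fern\'andez \cite{ABF87} for the Ising and $\varphi^4$ models. Van Engelenburg, Heeney and Lis \cite{EHL26} treated even potentials with non-negative third derivative on $[0,\infty)$. Wick ordering takes every polynomial of degree at least six out of this class once the lattice spacing is small. Panagiotis and Veitch \cite{PV26} treated all even single-site measures with super-Gaussian tails. They used the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS05}, building on the work of Duminil-Copin, Raoufi and Tassion \cite{DRT19} and on \cite{GKP24}. Sharpness at each lattice spacing $a$ does not pass to the continuum, since a bounded interval of values of $\sigma$ corresponds to a window of lattice couplings of width of order $a^2$. Moreover, the constants in \cite{PV26} come from estimates on single sites and edges, whereas the field at a site diverges as $a\to0$.

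We therefore work with \emph{blocks} $B_z=z+[-1,1]^2$, $z\in\Z^2$, each containing of order $a^{-2}$ sites. Let $\theta_N(\sigma)$ be the expectation of $\int_{B_0}\varphi$ for the lattice model in $(-N,N)^2$ with maximal boundary conditions. Let $D_z$ be the amount by which it decreases when the field is set to zero on $B_z$; precise definitions are in Sections~\ref{sec:prelim} and~\ref{sec:rc}. An OSSS inequality for blocks gives a lower bound on $\sum_zD_z$. The main step is the following upper bound.

\begin{theorem}\label{thm:comparison}
For every compact interval $J$ there is $C<\infty$ such that, for every $N\geq20$, every sufficiently small lattice spacing (depending on $N$ and $J$) and every $\sigma\in J$,
\[
\sum_{|z|\leq N/4}D_z\leq C\Big(\frac{\mathrm d\theta_N}{\mathrm d\sigma}+\theta_N\Big).
\]
\end{theorem}

Thus an infinite mass on a block has, on average, no more effect than a constant times the derivative with respect to the mass. To prove this, we take two independent fields $\varphi,\varphi'$ and use the double cluster representation of \cite{EHL26}, which assigns clusters to both $\varphi+\varphi'$ and $\varphi-\varphi'$. We bound $D_z$ in terms of the event that a cluster of each kind comes near $B_z$, while the derivative measures the overlap of these two clusters. The FKG inequality of \cite{EHL26} for the pair of cluster configurations does not cover our potentials. However, once $\varphi'$ is fixed, the \emph{positive} clusters of both kinds are increasing in $\varphi$, so we can join them along a ring of circuits. The cost depends on $\varphi'$. When every ring at a given scale is too costly we pass to the next scale, and this is rare enough for the errors to be summable. Comparisons of this type go back to Aizenman and Grimmett \cite{AG91}, and a multi-scale version appears in \cite{DGRS23}.

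\subsection{Paper organisation}

Section~\ref{sec:prelim} introduces the lattice approximation and proves regularity estimates that are uniform in the spacing and in the boundary conditions. Section~\ref{sec:rc} describes the random cluster representation and the local events used to join clusters. The OSSS inequality for blocks is proved in Section~\ref{sec:osss}, and Theorem~\ref{thm:comparison} in Section~\ref{sec:comparison}. We combine the two in Section~\ref{sec:lattice}, and return to the continuum in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definition of the lattice model}

Let $a\in\{2^{-2},2^{-3},\dots\}$ and $\mathbb L=a\Z^2$. We write $|\cdot|$ for the supremum norm. The sets $\Lambda_r(z)$, $\Lb_r(z)$ and $\partial\Lambda_r(z)$ consist of the $x\in\mathbb L$ with $|x-z|<r$, $|x-z|\leq r$ and $|x-z|=r$, respectively. We omit $z$ when it is $0$, and set $B_z=\Lb_1(z)$ for $z\in\Z^2$. Put
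\[
\int_AF=a^2\sum_{x\in A}F_x,\qquad\varphi(f)=\int f\varphi,\qquad\varphi(A)=\int_A\varphi.
\]
Norms and kernels of functions on $\mathbb L$ refer to this integral, and $\nabla,\Delta$ are the difference operators of mesh $a$. Let $G$ be the kernel of $(1-\Delta)^{-1}$ and $\|f\|_{-1}^2=\iint fGf$. Uniformly in $a$, the kernel $G$ decays exponentially and
\begin{equation}\label{eq:green}
0\leq G(x,y)\leq C\log\Big(2+\frac1{|x-y|+a}\Big).
\end{equation}

Let $\Lambda\subset\mathbb L$ be finite and let $\sigma,h$ be functions on $\Lambda$. Set $U_x(u)=\wick{P(u)+(\frac12-\sigma_x)u^2}$, with Wick ordering relative to the variance $G(0,0)$. The measure $\hat\mu^\xi_{\Lambda,\sigma,h}$ on fields equal to $\xi$ outside $\Lambda$ has density proportional to
\[
\exp\Big(-\frac12\sum_{xy\cap\Lambda\neq\emptyset}(\varphi_x-\varphi_y)^2-\int_\Lambda\big(U_x(\varphi_x)-h_x\varphi_x\big)\Big),
\]
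where the sum is over nearest-neighbour edges. In order to have a maximal boundary condition, we set $M=a^{-4}$ and let $\mu^\xi_{\Lambda,\sigma,h}$ be this measure conditioned on $\max_\Lambda|\varphi|\leq M$. We write $\mu^+$ for $\xi\equiv M$, and often omit $\sigma$ and $h$. For constant $\sigma$ and $N\geq7$, define
\[
\theta_N(\sigma)=\mu^+_{\Lambda_N,\sigma,0}[\varphi(B_0)].
\]

Unless stated otherwise, we assume that $|\xi|\leq M$, that $|h|\leq1$, that $\sigma$ takes values in a fixed compact interval $J$, and that $a$ is small enough. The constants $c,C>0$ depend only on $P$ and $J$.

\subsection{Correlation inequalities and the continuum limit}

The measure $\mu^\xi_{\Lambda,\sigma,h}$ is a nearest-neighbour ferromagnet with unit couplings, even single-site measures and an external field. We use the following standard properties \cite{Sim74,GJ87}. It has the Markov property, satisfies the FKG inequality, and is stochastically increasing in $\xi$. When $\xi,h\geq0$, Griffiths' inequalities show that its moments are non-negative and increasing in $\sigma$ and $h$. When $\xi=0$ and $h\geq0$, they are also increasing in $\Lambda$. In particular, $\theta_N(\sigma)$ is increasing in $\sigma$ and decreasing in $N$.

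We need three classical facts about the continuum theory.

\begin{proposition}[\cite{GRS75,Nel73,Sim73}; see {\cite[Chapter VIII]{Sim74}}]\label{prop:classical}
Let $\sigma\in\R$ and $h\geq0$ be constants.
\begin{enumerate}[(i)]
\item For $f_i\in C_c^\infty((-n,n)^2)$, the moment $\hat\mu^0_{\Lambda_n,\sigma,h}[\prod_i\varphi(f_i)]$ converges to $\langle\prod_i\varphi(f_i)\rangle_{n,\sigma,h}$ as $a\to0$.
\item For $f_i\geq0$, the latter increases with $n$ to a finite limit. The limits are Euclidean invariant and satisfy the Osterwalder--Schrader axioms, except possibly clustering.
\item If the truncated two-point function of the limit decays exponentially, then the theory has a unique vacuum and a positive mass gap.
\end{enumerate}
\end{proposition}

The next lemma, together with the Cauchy--Schwarz inequality, shows that (i) also holds with $\mu$ in place of $\hat\mu$.

\begin{lemma}\label{lem:crude}
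Assume only that $|a^2h|\leq4$. Then $\hat\mu^\xi_{\Lambda,\sigma,h}[\varphi_x^{2m}]\leq Ca^{-4m}$ for all $x\in\Lambda$. In particular, $\hat\mu^\xi_{\Lambda_n,\sigma,h}[\max_{\Lambda_n}|\varphi|>M]\leq Cn^2a^6$.
\end{lemma}

\begin{proof}
Choose $x\in\Lambda$ maximising $A=\hat\mu[\varphi_x^{2m}]^{1/2m}$. Integration by parts gives
\[
\hat\mu\Big[\varphi_x\Big(4\varphi_x-\sum_{y\sim x}\varphi_y+a^2U_x'(\varphi_x)-a^2h_x\Big)\Big]=1.
\]
Since $uU_x'(u)\geq cu^{2m}-C\log^m(1/a)$, we get $a^2A^{2m}\leq C(1+A^2+AM)$. As $m\geq2$, this implies $A\leq Ca^{-2}$. The last claim follows from Markov's inequality and a union bound.
\end{proof}

\subsection{Regularity}

We first bound the field in the middle of a box, uniformly in the boundary condition. The proof is a lattice version of the energy method for the stochastic quantisation equation \cite{DPD03,MW17}. For estimates independent of boundary data in the continuum, see \cite{MW20}. We repeatedly use Gaussian hypercontractivity: a polynomial $X$ of degree $j$ in Gaussian variables satisfies $\|X\|_p\leq p^{j/2}\|X\|_2$ for $p\geq2$.

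\begin{proposition}\label{prop:regular}
If $f$ is supported in $\Lb_5$ and $\|f\|_{-1}\leq1$, then the expectation of $e^{\varphi(f)}$ is at most $C$ under both $\hat\mu^\xi_{\Lambda_7,\sigma,h}$ and $\mu^\xi_{\Lambda_7,\sigma,h}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:crude} it suffices to treat $\hat\mu$. By convexity, $\log\hat\mu_h[e^{\varphi(f)}]\leq\hat\mu_{h+f}[\varphi(f)]$, and we bound the right-hand side. Pairing $f$ with the indicator of a site shows that $|a^2f|\leq3$, so Lemma~\ref{lem:crude} applies to the field $h+f$.

Using the same Brownian motions $(\beta_x)_{x\in\mathbb L}$, solve
\begin{align*}
\mathrm d\varphi&=(\Delta\varphi-U'(\varphi)+h+f)\,\mathrm d\tau+\sqrt2a^{-1}\mathrm d\beta&&\text{in }\Lambda_7,\text{ with }\varphi=\xi\text{ outside},\\
\mathrm dZ&=(\Delta-1)Z\,\mathrm d\tau+\sqrt2a^{-1}\mathrm d\beta&&\text{in }\mathbb L.
\end{align*}
Start them from their invariant laws, namely $\hat\mu_{h+f}$ and the centred Gaussian law with covariance $G$. In $\Lambda_7$, the difference $v=\varphi-Z$ satisfies
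\begin{equation}\label{eq:v}
\partial_\tau v=\Delta v+Z-U'(Z+v)+h+f.
\end{equation}
For $\rho\in[6,7)\cap a\Z$, let
\[
\cE_\rho=1+\sum_{xy\subset\Lb_\rho}(v_x-v_y)^2+\int_{\Lb_\rho}v^{2m}.
\]
Fix two such radii $\rho<\rho'$, and put $\ell=\rho'-\rho$ and $\cE=\cE_{\rho'}$. Let $\chi:\mathbb L\to[0,1]$ be $\ell^{-1}$-Lipschitz, equal to $1$ on $\Lb_\rho$ and to $0$ outside $\Lambda_{\rho'}$. We multiply \eqref{eq:v} by $\chi^2v$ and sum by parts, using
\begin{equation}\label{eq:cacc}
(v_x-v_y)(\chi_x^2v_x-\chi_y^2v_y)=(\chi_xv_x-\chi_yv_y)^2-v_xv_y(\chi_x-\chi_y)^2.
\end{equation}
Note that $|\int\chi^2vf|\leq\|\chi v\|_{H^1}\leq C\ell^{-1}\cE^{1/2}$. Expanding $U'(Z+v)$ in Wick powers of $Z$, we obtain
\begin{equation}\label{eq:energy}
c\,\cE_\rho\leq-\frac12\partial_\tau\int\chi^2v^2+C\ell^{-2}\cE^{1/2}+\sum\Big|\int\chi^2v^kY\Big|.
\end{equation}
The sum has a bounded number of terms. In each of them $Y=b\,\wick{Z^j}$, where $1\leq j,k\leq2m-1$ and $b$ is a bounded deterministic function supported in $\Lambda_7$.

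To estimate these terms, define for $\delta\in\{1,\frac12,\frac14,\dots\}$
\[
Y_\delta=e^{\delta^2\Delta}Y,\qquad Y'_\delta=\int_0^{\delta^2}\nabla e^{u\Delta}Y\,\mathrm du,\qquad\text{so that}\qquad\int wY=\int wY_\delta+\int\nabla w\cdot Y'_\delta.
\]
Let $\varepsilon=1/(8m^2)$ and $1/r=1-\varepsilon/2$. The covariance of $Y$ is at most $CG^j$ in absolute value, and $G^j(0,\cdot)$ is bounded in every $L^p$ with $1\leq p<\infty$. Young's convolution inequality therefore gives $\mathrm{Var}(\int\kappa Y)\leq C\|\kappa\|_r^2$ for every function $\kappa$. The heat kernel satisfies $\|p_u\|_r+u^{1/2}\|\nabla p_u\|_r\leq Cu^{-\varepsilon/2}$ uniformly in $a$. Hence $Y_\delta(x)$ and $\delta^{-1}Y'_\delta(x)$ are centred with variance at most $C\delta^{-2\varepsilon}$. By hypercontractivity, each moment of
\[
\mathcal N=1+\sum_Y\sum_\delta\delta^{2\varepsilon}\big(\|Y_\delta\|_{L^{2m}(\Lb_7)}+\delta^{-1}\|Y'_\delta\|_{L^{2m}(\Lb_7)}\big)
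\]
is bounded uniformly in $a$ and $\tau$.

Now take $w=\chi^2v^k$ and $q=2m/(2m-1)<2$. We have $\|w\|_q\leq C\cE^{1-1/2m}$. H\"older's inequality and the two-dimensional Sobolev inequality $\|v\|_{L^p(\Lb_{\rho'})}\leq C_p\cE^{1/2}$ give $\|\nabla w\|_q\leq C\ell^{-1}\cE^m$. Choosing $\delta\in(\cE^{-m}/2,\cE^{-m}]$, we find
\[
\Big|\int wY\Big|\leq\mathcal N\delta^{-2\varepsilon}\big(\|w\|_q+\delta\|\nabla w\|_q\big)\leq C\mathcal N\ell^{-1}\cE^{1-1/4m}.
\]

Let $\overline\E$ denote expectation at a uniform time in $[0,T]$. Since the second moments of $v$ are bounded in time, we can take $T$ so large that the time derivative in \eqref{eq:energy} contributes at most $1$, whatever $\chi$ is. With $\eta=2^{-8m-1}$, Young's inequality yields
\[
\overline\E[\cE_\rho]\leq\eta\,\overline\E[\cE_{\rho'}]+C(\rho'-\rho)^{-8m}.
\]
We iterate along $\rho_j=7-2^{-j}$ for $0\leq j\leq\log_2(1/a)$. Lemma~\ref{lem:crude} gives $\overline\E[\cE_{7-a}]\leq Ca^{-4m}$, so
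\[
\overline\E[\cE_6]\leq C\sum_{j\geq0}\eta^j2^{8mj}+Ca^{8m+1}a^{-4m}\leq C.
\]
As $Z$ is centred, $\hat\mu_{h+f}[\varphi(f)]=\overline\E[v(f)]\leq C\,\overline\E[\cE_6^{1/2}]\leq C$.
\end{proof}

By the Markov property, this bound and the next proposition hold in every domain containing $\Lambda_7$. In particular, $\theta_N\leq C$.

Let $\gamma$ be the law of the massless Gaussian free field $\psi$ on $Q=\Lambda_5$ with zero boundary values. If $g$ vanishes outside $Q$ and $0\leq F\leq1$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cm}
e^{-\|\nabla g\|_2^2}\,\gamma[F]^2\leq\gamma[F(\psi+g)]\leq e^{\|\nabla g\|_2^2/2}\,\gamma[F]^{1/2}.
\end{equation}

\begin{proposition}\label{prop:gauss}
Let $F$ be a function of the field in $\Lb_4$ with values in $[0,1]$, and let $\lambda\geq1$.
\begin{enumerate}[(i)]
\item If $\gamma[F]\leq e^{-\lambda}$, then $\mu^\xi_{\Lambda_7,\sigma,h}[F]\leq C\exp(-c\lambda^{1/2m})$.
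\item If $\gamma[F]\geq e^{-\lambda}$, then $\mu^\xi_{\Lambda_7,\sigma,h}[F]\geq\exp(-C\lambda^m)-Ca^6$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:crude}, it suffices to prove both bounds for $\hat\mu$, without the term $Ca^6$. Let $H$ be the harmonic extension of $\varphi|_{\partial Q}$ to $Q$. Given the field outside $Q$, the expectation of $F$ is
\begin{equation}\label{eq:cond}
\frac{\gamma[F(\psi+H)e^{-V}]}{\gamma[e^{-V}]},\qquad V=\int_Q\big(U(\psi+H)-h(\psi+H)\big).
\end{equation}

We begin by bounding $H$. The covariance $G^Q$ of $\gamma$ also satisfies \eqref{eq:green}. If $X$ is the exit point from $Q$ of simple random walk started at $x$, then
\[
G(x,y)=\E_x[G(X,y)]+G^Q(x,y)-\int_QG^Q(x,\cdot)G(\cdot,y),
\]
and the last integral is bounded. Put $L_x=\log(2+(a+\mathrm{dist}(x,\partial Q))^{-1})$. Taking $y=x$ gives $|G(x,x)-G^Q(x,x)|\leq CL_x$. Taking $y\in\partial Q$ gives $\E_x[G(X,y)]\leq CL_x$. Thus $H_x=\varphi(f)$ for a function $f$ with $\|f\|_{-1}^2\leq CL_x$, and Proposition~\ref{prop:regular} gives $\hat\mu[|H_x|^p]^{1/p}\leq CpL_x^{1/2}$. By Minkowski's inequality, $\cH=1+\|H\|_{L^{4m}(\Lb_5)}$ satisfies
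\begin{equation}\label{eq:H}
\hat\mu[\cH>u]\leq Ce^{-cu}.
\end{equation}
Let $\chi$ be a $1$-Lipschitz cutoff equal to $1$ on $\Lb_4$ and to $0$ outside $Q$. Summing \eqref{eq:cacc} with $v=H$ shows that $\|\nabla(\chi H)\|_2\leq C\cH$. We will apply \eqref{eq:cm} with $g=\chi H$.

Next we bound $V$ for fixed $H$, following Nelson \cite{Nel66}. Reordering with respect to $G^Q$, we have $V=\sum_{j=0}^{2m}\int_Qw_j\,\wick{\psi^j}_Q$, where $w_{2m}$ is a positive constant and $|w_j|\leq C(1+|H|+L)^{2m-j}$. Hence $\|V\|_{L^2(\gamma)}\leq C\cH^{2m}$. For $\delta\leq1/2$, write $\psi$ as the sum of a Gaussian field $\psi_\delta$ with covariance $G_\delta=\int_\delta^\infty e^{u\Delta_Q}\mathrm du$ and an independent one. Let $V_\delta$ be the conditional expectation of $V$ given $\psi_\delta$, which is obtained by replacing the Wick powers of $\psi$ by those of $\psi_\delta$. Since $G_\delta(x,x)\leq C\log(1/\delta)$, a pointwise lower bound on the integrand gives
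\[
V_\delta\geq-C\cH^{2m}-C\log^m(1/\delta).
\]
Moreover, $0\leq G_\delta\leq G^Q$ and $\int(G^Q-G_\delta)(x,\cdot)\leq\delta$. By the Cauchy--Schwarz inequality,
\[
\|V-V_\delta\|_2^2\leq C\cH^{4m}\max_{x,\,1\leq j\leq2m}\int(G^Q-G_\delta)(x,\cdot)\,G^Q(x,\cdot)^{j-1}\leq C\cH^{4m}\delta^{1/2}.
\]
Hypercontractivity now shows that $V<-C\cH^{2m}-C\log^m(1/\delta)$ with probability at most $C\exp(-c\delta^{-1/4m})$. Consequently,
\begin{equation}\label{eq:nelson}
\gamma[e^{-2V}]\leq\exp(C\cH^{2m}).
\end{equation}

For (i), we apply Jensen's inequality to the denominator of \eqref{eq:cond} and the Cauchy--Schwarz inequality to the numerator. By \eqref{eq:cm} and \eqref{eq:nelson}, the ratio is at most $\exp(C\cH^{2m}-\lambda/4)$. It is also at most $1$, so (i) follows from \eqref{eq:H}.

For (ii), we restrict to the event $\cH\leq C$, which has probability at least $1/2$. On it, the denominator is at most $C$, and $\alpha=\gamma[F(\psi+H)]\geq ce^{-2\lambda}$ by \eqref{eq:cm}. By the Jensen and H\"older inequalities, the numerator is at least
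\[
\alpha\exp\big(-\alpha^{-1}\gamma[F(\psi+H)V]\big)\geq\alpha\exp\big(-\alpha^{-1/p}\|V\|_p\big).
\]
Taking $p=2\lambda$ and using $\|V\|_p\leq Cp^m$ completes the proof.
\end{proof}

\section{Random cluster representation}\label{sec:rc}

\subsection{Edwards--Sokal coupling}

Given a field $\psi$ and independent uniform variables $\mathsf u_{xy}\in[0,1]$, declare the edge $xy$ \emph{open} if
\[
\mathsf u_{xy}<1-e^{-2\psi_x\psi_y}.
\]
Call the resulting configuration $\omega(\psi)$, and write $A\con\psi A'$ if $A$ and $A'$ intersect or are joined by an open path. We drop $\psi$ when it is the field $\varphi$ itself, and keep the notation $\mu$ for the joint law. The field has constant sign on each cluster. The set of open edges with positive endpoints is increasing in $(\psi,-\mathsf u)$, and the FKG inequality for a field extends to this pair.

Suppose that $h=0$. Given $|\varphi|$, the signs form an Ising model with couplings $|\varphi_x\varphi_y|$, and $\omega=\omega(\varphi)$ is its random cluster representation. Thus, given $(|\varphi|,\omega)$, the clusters that avoid the boundary carry independent uniform signs. For the Gaussian free field, this is the coupling of Lupu \cite{Lup16}.

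We also use the double cluster representation of \cite{EHL26}, which extends the cluster swapping of Sheffield \cite{She05}. Let $\varphi,\varphi'$ be independent, with the same $\Lambda$ and $\sigma$, with $h=0$, and with possibly different boundary conditions. Set
\begin{equation}\label{eq:st}
s=\frac{\varphi+\varphi'}{\sqrt2},\qquad t=\frac{\varphi-\varphi'}{\sqrt2},
\end{equation}
and define $\omega(s)$ and $\omega(t)$ using two independent families of uniform variables, jointly denoted by $\mathsf u$. We write $\Prob$ and $\E$ for the joint law. We have $\varphi_x\varphi_y+\varphi'_x\varphi'_y=s_xs_y+t_xt_y$, and the product of the two single-site measures is even in each of $s_x$ and $t_x$. Hence the signs of $s$ and $t$ are independent Ising models given $(|s|,|t|)$. This gives the following \emph{sign symmetry}: given $(|s|,|t|,\omega(s),\omega(t))$, all clusters of $s$ and of $t$ that avoid the boundary carry independent uniform signs.

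If $F$ is an even function of the field in a set $A$, then
\begin{equation}\label{eq:odd}
F(\varphi)-F(\varphi')\text{ is odd in }s|_A\text{ and odd in }t|_A.
\end{equation}
Indeed, the two sign changes send $(\varphi,\varphi')$ to $(-\varphi',-\varphi)$ and to $(\varphi',\varphi)$.

\subsection{Correlation inequalities}

In this subsection $\mu=\mu^\xi_{\Lambda,\sigma,0}$ with $\xi\geq0$, and the order is the coordinatewise order on pairs $(|\varphi|,\omega)$. With $k(\omega)$ the number of clusters avoiding the boundary, such a pair has density proportional to
\begin{equation}\label{eq:weight}
2^{k(\omega)}\prod_{xy\text{ closed}}e^{-|\varphi_x\varphi_y|}\prod_{xy\text{ open}}2\sinh|\varphi_x\varphi_y|
\end{equation}
with respect to a product measure. We define conditional laws through this density. For $A\subset\Lambda$, let $\mu_{\setminus A}$ be $\mu$ conditioned on $\varphi|_A=0$. For $\mu=\mu^+_{\Lambda_N,\sigma,0}$, the quantity in Theorem~\ref{thm:comparison} is
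\[
D_z=\mu[\varphi(B_0)]-\mu_{\setminus B_z}[\varphi(B_0)].
\]

The next lemma is the weak monotonicity property introduced in \cite{GKP24} and proved for real-valued spins in \cite[Section 3.4]{PV26}. We recall the argument, which also applies to the Gaussian free field with non-negative boundary values.

\begin{lemma}\label{lem:mono}
Condition $\mu$ on $|\varphi|$ in a set $A\subset\Lambda$ and on the states of some edges with no endpoint in $\Lambda\setminus A$. The resulting law of $(|\varphi|,\omega)$ satisfies the FKG inequality and is stochastically increasing in the prescribed values.
\end{lemma}

\begin{proof}
The density of $|\varphi|$ on $\Lambda\setminus A$ is proportional to an Ising partition function $\mathcal Z$. The couplings are $|\varphi_x\varphi_y|$ on the remaining edges, and spins are identified along the boundary and along prescribed open edges. Denoting the Ising spins by $\epsilon$, we have
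\[
\frac{\partial\log\mathcal Z}{\partial|\varphi_x|}=\sum_{y\sim x}|\varphi_y|\langle\epsilon_x\epsilon_y\rangle,\qquad x\in\Lambda\setminus A.
\]
By Griffiths' inequalities, this increases with $|\varphi|$ and with the identifications. The FKG and Holley criteria therefore give both claims for $|\varphi|$. Given $|\varphi|$, the remaining edges follow a random cluster measure, which satisfies the FKG inequality and increases with the couplings and the identifications. Both claims thus extend to the pair.
\end{proof}

In particular, $\mu_{\setminus A}$ is stochastically decreasing in $A$. The following lemma is a version for clusters of the comparison in \cite[Section 3.4]{PV26} between closing the edges at a site and setting the field there to zero.

\begin{lemma}\label{lem:close}
Let $\mu=\mu^+_{\Lambda_N,\sigma,0}$ and let $\mathcal C$ be the union of the clusters meeting a set $A$. Condition on $\mathcal C$ and on the configuration in it.
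\begin{enumerate}[(i)]
\item If $\mathcal C$ avoids $\partial\Lambda_N$, the law of $(|\varphi|,\omega)$ off $\mathcal C$ is dominated by $\mu_{\setminus A}$.
\item If $A=\partial\Lambda_N$, this law is dominated by $\mu^0_{\Lambda_N,\sigma,0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:weight}, the conditional law is that of the model with zero field on $\mathcal C$, reweighted by the factors $e^{-|\varphi_x\varphi_y|}$ of the closed edges leaving $\mathcal C$. These factors are decreasing. The claims follow from the two parts of Lemma~\ref{lem:mono}.
\end{proof}

\subsection{Local connections}

A \emph{circuit of $\psi$ at $z\in\Z^2$} is a simple cycle in $\{1<|x-z|<2\}$ that surrounds $B_z$, is open in $\omega(\psi)$, and on which $\psi>0$. The \emph{ring} of radius $k\geq3$ around $z$ is $\{w\in\Z^2:|w-z|=k\}$. We use planarity through two observations.
\begin{enumerate}
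\item[(P1)] Any two circuits at nearest neighbours of $\Z^2$ intersect, since their interiors overlap and neither interior contains the other.
\item[(P2)] A path from $\Lb_{k-2}(z)$ to the complement of $\Lambda_{k+2}(z)$ visits $B_w$ for some $w$ in the ring of radius $k$ around $z$. It therefore meets every circuit at $w$.
\end{enumerate}
Let $\cK_z(\psi)$ be the set of sites of $B_z$ joined to a circuit of $\psi$ at $z$ by an open path in $\Lambda_2(z)$. Define the events
\begin{gather*}
E_z(\psi)=\Big\{\int_{\cK_z(\psi)}\psi\geq1\Big\},\qquad O_z(s,t)=E_z(s)\cap\Big\{\int_{\cK_z(s)\cap\cK_z(t)}st\geq1\Big\},\\
W_z=\{B_z\not\leftrightarrow\partial\Lambda_4(z)\}.
\end{gather*}
The first two are increasing in the fields and in $-\mathsf u$, and they imply that the relevant circuits exist. The event $W_z$ is decreasing in $\omega$.

\begin{lemma}\label{lem:gff}
Let $\psi,\psi'$ be independent with law $\gamma$, and let $K\geq1$. With probability at least $1-Ce^{-cK^2}$, the event $O_0(\psi+K,\psi'+K)$ occurs, and $\psi+K$ has a positive open cycle in $\{3<|x|<4\}$ surrounding $\Lb_3$.
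\end{lemma}

\begin{proof}
The field $\psi+K$ is the free field with boundary value $K$. For $j\in\{1,3\}$, consider the event that an open path in the strip $\{j<x_2<j+1\}$ joins the left and right sides of $\partial Q$. By Lemma~\ref{lem:mono}, its probability decreases if we set the field to zero on the rest of $Q$. In the resulting model, the probability of no crossing is $\mathcal Z^{+-}/\mathcal Z^{++}$, where $\mathcal Z^{+\pm}$ is the Gaussian partition function of the strip with values $K$ and $\pm K$ at its ends. Comparing the energies of the two harmonic extensions gives
\[
\mathcal Z^{+-}/\mathcal Z^{++}=\exp\Big(-2K^2\sum_xq_x\Big);
\]
compare \cite{LW18}. The sum is over the sites of the strip adjacent to its left end, and $q_x$ is the probability that simple random walk from $x$ exits the strip at its right end. At least $c/a$ of these sites have $q_x\geq ca$, so the ratio is at most $e^{-cK^2}$. Crossings of the strip and of its three rotations are positive, and their union contains a cycle in $\{j<|x|<j+1\}$ surrounding $\Lb_j$. The same applies to $\psi'$.

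When the circuits at $0$ exist, each site of $B_0$ connected to $\partial Q$ belongs to the corresponding set $\cK_0$. Let $\cF$ be generated by the absolute values and the edge configurations of $\psi+K$ and $\psi'+K$, and let
\[
X=\int_{B_0}\big((\psi+K)(\psi'+K)-K^2\big).
\]
Averaging over cluster signs shows that the integral of $(\psi+K)(\psi'+K)$ over the sites of $B_0$ connected to $\partial Q$ in both configurations equals $K^2\int_{B_0}1+\E[X\mid\cF]$. By Jensen's inequality and hypercontractivity,
\[
\|\E[X\mid\cF]\|_p\leq\|X\|_p\leq C(K\sqrt p+p).
\]
We may assume that $K$ is large and take $p=cK^2$. The integral is then at least $3K^2$ outside an event of probability $e^{-cK^2}$. The same argument with $X=\psi(B_0)$ gives $E_0(\psi+K)$.
\end{proof}

We now transfer these estimates to the interacting field. The variable $X_z$ below measures the cost of creating $O_z(s,t)$ when $\varphi'$ is frozen.

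\begin{lemma}\label{lem:local}
There is a non-negative function $X_z$ of the field in $\Lambda_2(z)$ such that the following holds for every $\mu=\mu^\xi_{\Lambda_7(z),\sigma,h}$. Define $s,t$ by \eqref{eq:st}, with $\varphi$ of law $\mu$.
\begin{enumerate}[(i)]
\item We have $\mu[X_z^2]\leq C$. For every fixed $\varphi'$ with $X_z(\varphi')\leq\log(1/a)$, the event $O_z(s,t)$ has probability at least $e^{-X_z(\varphi')}$.
\item The events $E_z(\varphi)$, $E_z(-\varphi)$ and $W_z$ have probability at least $c$. So does $O_z(s,t)$ when $\varphi'$ is an independent field with any boundary condition.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z=0$. Let $\kappa(\varphi')$ be the least integer $K\geq1$ such that $O_0(s,t)$ has probability at least $1/2$ when $\varphi=\psi+\sqrt2K$ and $\psi$ has law $\gamma$. If $\varphi'$ is independent with law $\gamma$, then $s-K$ and $t-K$ are independent with law $\gamma$. Lemma~\ref{lem:gff} and Markov's inequality give $\gamma[\kappa>K]\leq Ce^{-cK^2}$. By Proposition~\ref{prop:gauss}(i), each moment of $\kappa$ under $\mu$ is bounded.

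For fixed $\varphi'$, let $F(\varphi)$ be the probability of $O_0(s,t)$ given both fields. By \eqref{eq:cm}, $\gamma[F]\geq e^{-C\kappa^2}$. Proposition~\ref{prop:gauss}(ii) then gives $\mu[F]\geq\exp(-C_1\kappa^{2m})-Ca^6$ for some $C_1\geq1$. This proves (i) with $X_0=2C_1\kappa^{2m}$. The last claim of (ii) follows from (i).

For $E_0(\pm\varphi)$, use Lemma~\ref{lem:gff} with a large fixed $K$, followed by \eqref{eq:cm} and Proposition~\ref{prop:gauss}(ii). For $W_0$, argue in the same way with a shift $g$ equal to $K$ on $\Lb_2$ and to $-K$ on $\{3\leq|x|\leq4\}$. With probability at least $1/2$, the field $\psi+g$ has both a positive and a negative cycle separating $B_0$ from $\partial\Lambda_4$. No open path can meet both.
\end{proof}

\section{Proof of the OSSS inequality for blocks}\label{sec:osss}

Let $\mu=\mu^+_{\Lambda_N,\sigma,0}$. A \emph{block exploration} reveals blocks $B_z\subset\Lambda_N$ one at a time, each at most once. Revealing a block means revealing $|\varphi|$ on it and $\omega$ on the edges inside it. The next block, and the decision to stop, depend only on what has been revealed.

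\begin{proposition}\label{prop:osss}
Suppose that a block exploration determines an event $A$, and let $\delta_z$ be the probability that it reveals $B_z$. For every bounded increasing function $F$ of $(|\varphi|,\omega)$,
\[
\Cov_\mu(F,\one_A)\leq2\sum_z\delta_z\big(\mu[F]-\mu_{\setminus B_z}[F]\big).
\]
\end{proposition}

We use the interpolation of \cite{OSSS05,DRT19}, in its two-function form (see also \cite{Hut20}). In \cite{PV26}, the effect of resampling a site is bounded by comparison with the configuration in which the field vanishes there. We apply this device to a whole block, so that the number of sites in a block does not appear.

\begin{proof}
By a \emph{coordinate} we mean a site of $\Lambda_N$ or an edge meeting $\Lambda_N$. We only consider orderings of the coordinates in which each edge follows its endpoints in $\Lambda_N$. Given an ordering and a number in $[0,1]$ for each coordinate, we construct a configuration sequentially. At each coordinate, we apply to its number the quantile function of its conditional law given the earlier values. If the next coordinate is always chosen from past information, and its number is uniform and independent of that information, then the result has law $\mu$.

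Let $\mathsf U,\mathsf V$ be independent families of uniform variables indexed by the coordinates. Run the exploration, sampling coordinates with $\mathsf U$ as they are revealed. Suppose that it reveals $B_{z_1},\dots,B_{z_\tau}$, and let $\Sigma_j$ be the set of coordinates first revealed at step $j$. Complete the resulting order by a fixed rule. Let $\cF_j$ be generated by the first $j$ steps and the variables $\mathsf U$ used in them.

For $j\geq0$, let $\zeta^j$ be the configuration constructed in this order, using $\mathsf U$ on $\Sigma_{j+1}\cup\dots\cup\Sigma_\tau$ and $\mathsf V$ elsewhere. By the first paragraph, $\zeta^j$ has law $\mu$ given $\cF_j$. Moreover, $\one_A(\zeta^0)$ is a function of $\mathsf U$, while $\zeta^\tau$ has law $\mu$ given $\mathsf U$. Therefore
\begin{equation}\label{eq:hybrid}
\Cov_\mu(F,\one_A)=\E\big[\one_A(\zeta^0)(F(\zeta^0)-F(\zeta^\tau))\big]\leq\sum_{j\geq1}\sum_z\E\big[|F(\zeta^j)-F(\zeta^{j-1})|\one_{\{j\leq\tau,\,z_j=z\}}\big].
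\end{equation}
The event $\{j\leq\tau,z_j=z\}$ belongs to $\cF_{j-1}$. On this event, construct $\zeta^*$ with the same order and numbers as $\zeta^j$, but using the conditional laws of $\mu_{\setminus B_z}$. It has law $\mu_{\setminus B_z}$ given $\cF_j$.

By induction along the order, $\zeta^*\leq\zeta^j$ and $\zeta^*\leq\zeta^{j-1}$. Indeed, $\zeta^*$ vanishes on $\Sigma_j$. At every other coordinate, the three constructions use the same number. The conditional laws there are ordered by Lemma~\ref{lem:mono}, after averaging over the sites of $B_z$ that have not yet been sampled. It follows that
\[
|F(\zeta^j)-F(\zeta^{j-1})|\leq F(\zeta^j)+F(\zeta^{j-1})-2F(\zeta^*).
\]
Given $\cF_{j-1}$, the right-hand side has expectation $2(\mu[F]-\mu_{\setminus B_z}[F])$. Substituting in \eqref{eq:hybrid} and summing over $j$ proves the result.
\end{proof}

We will apply the proposition to the increasing function
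\begin{equation}\label{eq:FN}
F_N=\int_{B_0}|\varphi_x|\one_{\{x\leftrightarrow\partial\Lambda_N\}}.
\end{equation}
Under both $\mu$ and $\mu_{\setminus B_z}$, this is the conditional expectation of $\varphi(B_0)$ given $(|\varphi|,\omega)$. Hence $\theta_N=\mu[F_N]$ and $D_z=\mu[F_N]-\mu_{\setminus B_z}[F_N]\in[0,\theta_N]$.

\section{Proof of Theorem~\ref{thm:comparison}}\label{sec:comparison}

We start with the gluing estimate. For an integer $R$, let $\mathcal O_R(z)$ be the event that, for some $k\in[R+2,2R-2]$, the event $O_w(s,t)$ occurs at every $w$ in the ring of radius $k$ around $z$. By (P1) and (P2), it has the following consequence.
\begin{enumerate}
\item[(P3)] On $\mathcal O_R(z)$, there is a set $\cK\subset\Lambda_{2R}(z)$ on which $s,t>0$ and $\int_{\cK}st\geq1$. Every open path of $\omega(s)$ from $\Lb_R(z)$ to $\partial\Lambda_{2R}(z)$ is connected in $\omega(s)$ to every site of $\cK$, and likewise for $\omega(t)$.
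\end{enumerate}
Below, the \emph{data outside} a set consist of the fields outside it and the variables $\mathsf u$ of the edges that do not meet it.

\begin{lemma}\label{lem:glue}
There is a constant $C_0$ such that, for every $b>0$, the following holds for some $R_0=R_0(b)\geq28$. Let $\varphi,\varphi'$ be independent fields in $\Lambda_N$ with arbitrary boundary conditions. Assume that $R\geq R_0$, $\Lambda_{2R}(z)\subset\Lambda_N$ and $C_0N\leq\log(1/a)$. Let $0\leq F\leq\overline F$, where $F$ is increasing in $(\varphi,-\mathsf u)$ for fixed $\varphi'$, and $\overline F$ depends only on the data outside $\Lambda_{2R}(z)$. Then
\[
\E[F]\leq e^{C_0R}\,\E[F\one_{\mathcal O_R(z)}]+e^{-bR}\,\E[\overline F].
\]
\end{lemma}

\begin{proof}
Consider the rings around $z$ of radii $k=R+14i$, where $1\leq i\leq R/14-1$. Call a ring \emph{cheap} if the sum of $X_w(\varphi')$ over its points is at most $C_0R$.

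Fix one ring and split its $8k\leq16R$ points into classes modulo $14\Z^2$. Within a class, the boxes $\Lambda_7(w)$ are disjoint and non-adjacent. Given $\varphi'$ outside their union, the variables $X_w$ are therefore independent. By Lemma~\ref{lem:local}(i), their second moments are bounded. We apply Chebyshev's inequality to each class and choose $C_0$ large. Given $\varphi'$ outside $\{k-7<|x-z|<k+7\}$, the ring then fails to be cheap with probability at most $C/R$.

These annuli are disjoint and lie in $\Lambda_{2R}(z)$. Hence, given the data outside $\Lambda_{2R}(z)$, the probability that no ring is cheap is at most
\[
(C/R)^{\lfloor R/14\rfloor-1}\leq e^{-bR},
\]
provided that $R_0$ is large. This event contributes at most $e^{-bR}\E[\overline F]$ to $\E[F]$.

Now fix $\varphi'$ for which some ring is cheap. On this ring, $X_w\leq C_0R\leq\log(1/a)$. Both $s$ and $t$ are increasing in $\varphi$, so the events $O_w(s,t)$ are increasing in $(\varphi,-\mathsf u)$. The FKG inequality and Lemma~\ref{lem:local}(i) give
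\[
\E[F\one_{\mathcal O_R(z)}\mid\varphi']\geq\E[F\mid\varphi']\prod_we^{-X_w(\varphi')}\geq e^{-C_0R}\,\E[F\mid\varphi'].
\]
Integrating over $\varphi'$ completes the proof.
\end{proof}

It is essential that $b$ can be taken arbitrarily large while $C_0$ stays fixed.

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $\varphi,\varphi'$ be independent with law $\mu=\mu^+_{\Lambda_N,\sigma,0}$. On $\partial\Lambda_N$ we have $s=\sqrt2M$ and $t=0$. Writing $t^+=\max(t,0)$, define
\[
I(A)=\E\Big[\int_{y\in B_0}\int_{x\in A}t_y^+\,t_x^+\,s_x^+\,\one_{\{y\con tx\}}\one_{\{x\con s\partial\Lambda_N\}}\Big].
\]
This is a non-negative additive function of $A\subset\Lambda_N$. Since $\varphi^2-\varphi'^2=2st$, sign symmetry gives
\begin{equation}\label{eq:derivative}
\frac{\mathrm d\theta_N}{\mathrm d\sigma}=\Cov_\mu\Big(\varphi(B_0),\int_{\Lambda_N}\varphi^2\Big)=\sqrt2\,\E\Big[t(B_0)\int_{\Lambda_N}st\Big]=2\sqrt2\,I(\Lambda_N).
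\end{equation}
For $16\leq|z|\leq N/4$ and integers $4\leq R\leq|z|/2$, set
\[
T_R=\int_{y\in B_0}t_y^+\one_{\{y\con t\Lb_R(z)\}},\qquad\Gamma_R=\one_{\{\Lb_R(z)\con s\partial\Lambda_N\}},\qquad\pi_z(R)=\E[T_R\Gamma_R].
\]
Only positive paths contribute to $T_R\Gamma_R$. This product is therefore increasing in $(\varphi,-\mathsf u)$ for fixed $\varphi'$. It is also increasing in $R$, and depends only on the data outside $\Lambda_R(z)$.

\medskip\noindent\emph{Step 1: $D_z\leq C\pi_z(4)$.}
On $W_z$, the clusters meeting $B_z$ avoid $\partial\Lambda_N$ and do not contribute to $F_N$. By Lemma~\ref{lem:close}(i), $\mu[F_N\mid W_z]\leq\mu_{\setminus B_z}[F_N]$. Let $F(\varphi)=\mu[W_z\mid\varphi]$, which is an even function of the field in $\Lb_4(z)$ with values in $[0,1]$. Then
\[
\mu[W_z]\,D_z\leq-\Cov_\mu(F_N,\one_{W_z})=-\Cov_\mu(\varphi(B_0),F)=-\frac1{\sqrt2}\E\big[t(B_0)\big(F(\varphi)-F(\varphi')\big)\big].
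\]
Fix $y\in B_0$ and average $t_y(F(\varphi)-F(\varphi'))$ over the cluster signs. If $y$ is not connected to $\Lb_4(z)$ in $\omega(t)$, flipping its cluster shows that the average vanishes. If $\Gamma_4=0$, flipping all clusters of $s$ that meet $\Lb_4(z)$ shows the same, by \eqref{eq:odd}. Since $t$ is symmetric given $s$, the last expectation is at most $2\pi_z(4)$ in absolute value. Finally, $\mu[W_z]\geq c$ by Lemma~\ref{lem:local}(ii).

\medskip\noindent\emph{Step 2: $\pi_z(R)\leq e^{C_2|z|}\theta_N$ for some constant $C_2$.}
We have $T_R\leq T$ and $\Gamma_R\leq\Gamma$, where
\[
T=\int_{y\in B_0}t_y^+\one_{\{y\con t\partial\Lambda_7\}},\qquad\Gamma=\one_{\{\Lb_{2|z|}\con s\partial\Lambda_N\}}.
\]
Let $\E'$ denote expectation given the data outside $\Lambda_7$, which determine $\Gamma$. Let $A$ be the event that $t$ has a circuit at $0$, and $A'$ the event that some such circuit is connected to $\partial\Lambda_7$. Both $T$ and $A$ are increasing in $(\varphi,-\varphi',-\mathsf u)$, and $A$ has conditional probability at least $c$ by Lemma~\ref{lem:local}(ii). On $A'$, every site of $B_0$ connected to $\partial\Lambda_7$ has $t>0$. Moreover, $A'$ is unaffected by the signs of the clusters avoiding $\partial\Lambda_7$. The FKG inequality, sign symmetry in $\Lambda_7$ and Proposition~\ref{prop:regular} thus give
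\[
c\,\E'[T]\leq\E'[T\one_A]=\E'[T\one_{A'}]=\E'[t(B_0)\one_{A'}]\leq C.
\]
Hence $\pi_z(R)\leq C\,\E[\Gamma]$.

Now require $E_w(s)$ for every $w$ in the ring of radius $2|z|+2$ around $0$, and for every $w\in\Z^2$ on a horizontal segment from $0$ to this ring. There are at most $C|z|$ such events. Like $\Gamma$, they are increasing in $(\varphi,\varphi',-\mathsf u)$. If they all occur and $\Gamma=1$, then $\cK_0(s)$ is connected to $\partial\Lambda_N$, by (P1) and (P2). By the FKG inequality and Lemma~\ref{lem:local}(ii),
\[
e^{-C|z|}\,\E[\Gamma]\leq\E\Big[\int_{B_0}s_x\one_{\{x\con s\partial\Lambda_N\}}\Big]=\E[s(B_0)]=\sqrt2\,\theta_N.
\]

\medskip\noindent\emph{Step 3: iteration over scales.}
Take $b=C_0+4C_2+4$ and $R_0=R_0(b)$ in Lemma~\ref{lem:glue}. The blocks with $|z|<4R_0$ contribute at most $C\theta_N$ to the sum in the theorem, so assume that $|z|\geq4R_0$. For $R_0\leq R\leq|z|/4$, apply the lemma with $F=T_R\Gamma_R$ and $\overline F=T_{2R}\Gamma_{2R}$. By (P3), $\E[F\one_{\mathcal O_R(z)}]\leq I(\Lambda_{2R}(z))$. Therefore
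\[
\pi_z(R)\leq e^{C_0R}I(\Lambda_{2R}(z))+e^{-bR}\pi_z(2R).
\]
Let $R_j=2^jR_0$, and let $\ell$ be such that $|z|/4<R_\ell\leq|z|/2$. Since $R_0+\dots+R_{j-1}=R_j-R_0$, iterating and using Steps 1 and 2 gives
\begin{align*}
D_z&\leq Ce^{bR_0}\Big(\sum_{j<\ell}e^{-(b-C_0)R_j}I(\Lambda_{2R_j}(z))+e^{-bR_\ell}e^{C_2|z|}\theta_N\Big)\\
&\leq C\sum_{j<\ell}e^{-R_j}I(\Lambda_{2R_j}(z))+Ce^{-|z|}\theta_N.
\end{align*}
Each site lies in $\Lambda_{2R_j}(z)$ for at most $CR_j^2$ values of $z$. Summing over $z$ and using \eqref{eq:derivative} proves the theorem.
\end{proof}

\section{Sharpness for the lattice approximation}\label{sec:lattice}

Set $\theta_j=1$ for $0\leq j<7$, and define
\[
S_N=\sum_{j=0}^{N-1}\theta_j,\qquad\vartheta_N=\limsup_{a\to0}\theta_N,\qquad\vartheta_\infty=\lim_{N\to\infty}\vartheta_N.
\]
The last limit exists by monotonicity. The aim of this section is the following result.

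\begin{theorem}\label{thm:lattice}
There is $\sigma_1\in[-\infty,\infty]$ with the following properties. For $\sigma<\sigma_1$, the sequence $\vartheta_N(\sigma)$ decays exponentially in $N$. For every compact interval $J$ there is $c>0$ such that $\vartheta_\infty(\sigma')\geq c(\sigma'-\sigma)$ whenever $\sigma,\sigma'\in J$ and $\sigma_1<\sigma<\sigma'$.
\end{theorem}

We first derive the differential inequality, using explorations of the kind introduced in \cite{DRT19}.

\begin{lemma}\label{lem:diff}
For $N\geq20$, $\sigma\in J$ and $a$ small enough depending on $N$ and $J$,
\[
\frac{\mathrm d\theta_N}{\mathrm d\sigma}+\theta_N\geq c\,\frac N{S_N}\,\theta_N.
\]
\end{lemma}

\begin{proof}
Let $\mu=\mu^+_{\Lambda_N,\sigma,0}$. For $4\leq k\leq N/4$, let $A_k=\{B_0\leftrightarrow\partial\Lambda_k\}$. The function $F_N$ in \eqref{eq:FN} vanishes outside $A_k$, and $A_k$ is disjoint from $W_0$. Hence
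\[
\Cov_\mu(F_N,\one_{A_k})=\theta_N(1-\mu[A_k])\geq c\,\theta_N.
\]
Explore as follows. As long as some unrevealed block $B_z$ with $|z|<k$ contains a site of $\partial\Lambda_k$, or a site joined to $\partial\Lambda_k$ by revealed open edges, reveal the first such block in a fixed order. This exploration determines $A_k$. It reveals $B_z$ only if $B_z\leftrightarrow\partial\Lambda_j(z)$, where $j=k-|z|\geq1$.

For $j\geq7$, we treat positive and negative paths separately and use monotonicity in the boundary condition. This gives
\[
\delta_z\leq2\mu^+_{\Lambda_j}[B_0\leftrightarrow\partial\Lambda_j]\leq C\mu^+_{\Lambda_j}\big[\{B_0\leftrightarrow\partial\Lambda_j\}\cap E_0(\varphi)\big]\leq C\theta_j.
\]
The second inequality follows from the FKG inequality and Lemma~\ref{lem:local}(ii). The third holds because $F_j\geq1$ on the intersection. For $j<7$, the bound $\delta_z\leq\theta_j$ is trivial. Summing Proposition~\ref{prop:osss} over $k$, we get
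\[
cN\theta_N\leq S_N\sum_{|z|\leq N/4}D_z,
\]
and Theorem~\ref{thm:comparison} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We follow \cite[Lemma 3.1]{DRT19}, taking the limit in $a$ before the limit in $N$. Put $\overline S_N=\limsup_{a\to0}S_N$, which is increasing in $\sigma$, and
\[
\sigma_1=\inf\Big\{\sigma:\limsup_{N\to\infty}\frac{\log\overline S_N(\sigma)}{\log N}\geq1\Big\}.
\]
Lemma~\ref{lem:diff} bounds the logarithmic derivative of $e^\sigma\theta_N$ from below. Since $\theta_N\leq C$, integration gives
\begin{equation}\label{eq:integrated}
\vartheta_N(\sigma)\leq C\exp\big(-c(\sigma'-\sigma)N/\overline S_N(\sigma')\big),\qquad\sigma<\sigma'\text{ in }J.
\end{equation}
Let $\sigma<\sigma'<\sigma''<\sigma_1$, and choose $J$ containing these three points. For some $\alpha>0$ and all large $N$, we have $\overline S_N(\sigma'')\leq N^{1-\alpha}$. By \eqref{eq:integrated}, $\vartheta_N(\sigma')$ is summable, so $\overline S_N(\sigma')$ is bounded. A second application of \eqref{eq:integrated} shows that $\vartheta_N(\sigma)$ decays exponentially.

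Now let $\sigma_1<\sigma<\sigma'$ with $\sigma,\sigma'\in J$. Integrating the derivative of $e^\sigma\theta_i$ gives $\theta_i(\sigma')/i\geq c\int_\sigma^{\sigma'}\theta_i/S_i$ for $i\geq20$. We use $\theta_i/S_i\geq\log(S_{i+1}/S_i)$, sum over $i<n$ and let $a\to0$. The result is
\[
\sum_{i=20}^{n-1}\frac{\vartheta_i(\sigma')}i\geq c(\sigma'-\sigma)\big(\log\overline S_n(\sigma)-C\big).
\]
Dividing by $\log n$ and taking the upper limit yields $\vartheta_\infty(\sigma')\geq c(\sigma'-\sigma)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first identify $\sigma_1$ with the critical point of the continuum theory.

\begin{lemma}\label{lem:identify}
For $\sigma\in J$, we have $c\,\vartheta_\infty(\sigma)\leq\mg^*(\sigma)\leq\vartheta_\infty(\sigma)$. In particular, $\sigma_1=\sigma_c$.
\end{lemma}

\begin{proof}
For the upper bound, fix $N\geq7$ and $n\geq N+7$. Let $\mu=\mu^0_{\Lambda_n,\sigma,h}$ and $Y=\varphi(\Lambda_N)$. Reweighting by $e^{-hY}$ removes the external field in $\Lambda_N$. The Markov property and monotonicity in the boundary condition therefore give
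\[
\mu[\varphi(B_0)e^{-hY}]\leq\theta_N\,\mu[e^{-hY}].
\]
By Proposition~\ref{prop:regular} and H\"older's inequality, $\mu[\exp((|Y|+|\varphi(B_0)|)/C_N)]\leq C$ for some $C_N$ independent of $a$, $n$ and $h$. Increasing $C_N$, we deduce that $\mu[\varphi(B_0)]\leq\theta_N+C_Nh$ for $0<h\leq1/C_N$. Choose $f\in C_c^\infty((-1,1)^2)$ with $0\leq f\leq1$ and $\int f=1$. Then $\mu[\varphi(f)]\leq\mu[\varphi(B_0)]$ by Griffiths' inequality. Letting successively $a\to0$, $n\to\infty$, $h\to0$ and $N\to\infty$ gives $\mg^*\leq\vartheta_\infty$.

For the lower bound, let $N\geq20$, $h\in(0,1]$ and $g=\frac19\sum_{|z|\leq N-12}\one_{B_z}\leq1$. For each $z$ in this sum, $\mu^+_{\Lambda_N,\sigma,0}[\varphi(B_z)]\geq\theta_{2N}$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\mu^+_{\Lambda_N,\sigma,0}[e^{h\varphi(g)}]\geq\exp(chN^2\theta_{2N}).
\end{equation}
Let $\mathcal C$ be the set of sites joined to $\partial\Lambda_N$ by a lattice path on which $\varphi>0$, and let $A=\{\mathcal C\cap\Lb_{N-10}=\emptyset\}$. By (P2), $A$ occurs if $E_w(-\varphi)$ holds at every $w$ in the ring of radius $N-8$ around $0$. The FKG inequality and Lemma~\ref{lem:local}(ii) give $\mu^+_{\Lambda_N,\sigma,hg}[A]\geq e^{-CN}$.

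On $A$, condition on $\mathcal C$ and on the field at its sites and their neighbours. The remaining domain contains the support of $g$ and has non-positive boundary values. We raise these values to zero and then enlarge the domain to $\Lambda_N$. Both operations increase the expectation of $e^{h\varphi(g)}$, the second by Griffiths' inequality. Hence
\begin{equation}\label{eq:surface}
\mu^+_{\Lambda_N,\sigma,0}[e^{h\varphi(g)}]\leq e^{CN}\mu^+_{\Lambda_N,\sigma,0}[e^{h\varphi(g)}\one_A]\leq e^{CN}\mu^0_{\Lambda_N,\sigma,0}[e^{h\varphi(g)}].
\end{equation}
Choose $f\in C_c^\infty((-N,N)^2)$ with values in $[0,1]$ and equal to $1$ on $[-N+1,N-1]^2$. By convexity and Griffiths' inequality, the logarithm of the last expectation is at most $h\,\mu^0_{\Lambda_N,\sigma,h}[\varphi(f)]$. By Proposition~\ref{prop:classical}, this converges as $a\to0$ to at most $4hN^2\mg(\sigma,h)$. Combining \eqref{eq:jensen} and \eqref{eq:surface}, we get
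\[
c\,\vartheta_{2N}\leq4\mg(\sigma,h)+\frac C{hN}.
\]
It remains to let $N\to\infty$ and then $h\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item (iii) follows from Theorem~\ref{thm:lattice} and Lemma~\ref{lem:identify}.

For (i), let $z\in\Z^2$ with $N=|z|-1\geq7$, and let $n\geq|z|+7$. Given the field outside $\Lambda_N$, the expectation of $\varphi(B_0)$ lies in $[-\theta_N,\theta_N]$. By Proposition~\ref{prop:regular},
\[
\mu^0_{\Lambda_n,\sigma,0}[\varphi(B_0)\varphi(B_z)]\leq\theta_N\,\mu^0_{\Lambda_n,\sigma,0}[|\varphi(B_z)|]\leq C\theta_N.
\]
The lattice two-point function is non-negative, so we may bound $|f|$ and $|g_x|$ by multiples of sums of a bounded number of indicators of blocks. We then let $a\to0$ and $n\to\infty$. For $\sigma<\sigma_c$, Theorem~\ref{thm:lattice} gives the stated decay, bounded values of $x$ being covered by Proposition~\ref{prop:regular}. Uniqueness of the vacuum and the mass gap follow from Proposition~\ref{prop:classical}(iii).

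For (ii), we use Lemma~\ref{lem:glue} to implement the principle of Lebowitz \cite{Leb77} that equality of energies implies equality of even correlations. Fix $\sigma_c<\sigma<\sigma'$. We show that
\begin{equation}\label{eq:lro}
\langle\varphi(f)\varphi(f_x)\rangle_{\sigma',0}\geq\vartheta_\infty(\sigma)^2\qquad\text{for all }x\in\R^2,
\end{equation}
which suffices because $\vartheta_\infty(\sigma)>0$. Constants may now depend on $\sigma'-\sigma$. Choose $z\in\Z^2$ with $|z-x|\leq1$, an integer $R\geq\max(|z|+1,R_0(1))$, and $N\geq4R+24$.

Let $\Lambda'=\Lb_{N-12}$ and $Y=\int_{\Lambda'}\varphi^2$. For $\lambda\in[\sigma,\sigma']$, let $\nu^+_\lambda$ and $\nu^0_\lambda$ be the measures $\mu^+_{\Lambda_N}$ and $\mu^0_{\Lambda_N}$ with $h=0$, and with parameter $\lambda$ on $\Lambda'$ and $\sigma$ elsewhere. By Lemmas~\ref{lem:mono} and~\ref{lem:local}(ii), the events $W_w$ with $|w|=N-8$ all occur with $\nu^+_{\sigma'}$-probability at least $e^{-CN}$. In that case $\Lambda'\not\leftrightarrow\partial\Lambda_N$. Lemma~\ref{lem:close}(ii) therefore gives
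\[
\nu^+_\sigma[e^{(\sigma'-\sigma)Y}]\leq e^{CN}\nu^+_\sigma\big[e^{(\sigma'-\sigma)Y}\one_{\{\Lambda'\not\leftrightarrow\partial\Lambda_N\}}\big]\leq e^{CN}\nu^0_\sigma[e^{(\sigma'-\sigma)Y}].
\]
Taking logarithms, we obtain $\int_\sigma^{\sigma'}(\nu^+_\lambda[Y]-\nu^0_\lambda[Y])\,\mathrm d\lambda\leq CN$. Fix $\lambda$ at which the integrand is at most $CN$.

Let $\varphi,\varphi'$ be independent with laws $\nu^+_\lambda,\nu^0_\lambda$. Both $s$ and $t$ are now positive on $\partial\Lambda_N$. By sign symmetry,
\[
\nu^+_\lambda[\varphi_y^2]-\nu^0_\lambda[\varphi_y^2]=2\iota_y,\qquad\iota_y:=\E\big[s_yt_y\one_{\{y\con s\partial\Lambda_N\}}\one_{\{y\con t\partial\Lambda_N\}}\big]\geq0.
\]
Thus $\int_{\Lambda'}\iota\leq CN$, and some $w\in\Z^2$ with $|w|\leq N/2$ satisfies $\int_{\Lambda_{2R}(w)}\iota\leq CR^2/N$. Let $F$ be the indicator that $\Lb_R(w)$ is connected to $\partial\Lambda_N$ in both $\omega(s)$ and $\omega(t)$. It is increasing in $(\varphi,-\mathsf u)$. Lemma~\ref{lem:glue} with $\overline F=1$, together with (P3), gives
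\[
\E[F]\leq\varepsilon_{R,N}:=CR^2e^{C_0R}/N+e^{-R}.
\]
Let $\Phi=\varphi(B_w)\varphi(B_{w+z})-\varphi'(B_w)\varphi'(B_{w+z})$. By \eqref{eq:odd} and sign symmetry, $\E[\Phi]=\E[\Phi F]$. This is at most $C\varepsilon_{R,N}^{1/2}$, by the Cauchy--Schwarz inequality and Proposition~\ref{prop:regular}. The Griffiths and FKG inequalities now yield
\[
\mu^0_{\Lambda_N,\sigma',0}[\varphi(f_w)\varphi(f_{w+x})]\geq\nu^0_\lambda[\varphi(B_w)\varphi(B_{w+z})]\geq\theta_{2N}(\sigma)^2-C\varepsilon_{R,N}^{1/2}.
\]
The point $w$ may depend on $a$, but it ranges over a finite set. For large $N$, Proposition~\ref{prop:classical} thus bounds the upper limit of the left-hand side, as $a\to0$, by $\langle\varphi(f)\varphi(f_x)\rangle_{\sigma',0}$. Letting $N\to\infty$ and then $R\to\infty$ proves \eqref{eq:lro}. Since $\langle\varphi(f)\rangle_{\sigma',0}=0$, clustering fails and the vacuum is degenerate.
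\end{proof}

\end{document}
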